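\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbS}{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Central polynomials of degree $4n-4$ for $n\times n$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

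\begin{document}

\begin{abstract}
For every $n\geq 2$ we write down a multilinear central polynomial of degree $4n-4$ for the algebra of $n\times n$ matrices over a field of characteristic different from $2$. The least degree of a central polynomial therefore grows linearly in $n$. Formanek's conjecture, which predicts the value $(n^2+3n-2)/2$ and holds for $n\leq 3$, is false for every $n\geq 4$. The proof expresses the traces of shuffled standard polynomials as Gaussian moments of a determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $K$ be a field. The theorem of Amitsur and Levitzki \cite{AL} says that the standard polynomial
\begin{equation}\label{eq:standard}
  s_m(x_1,\ldots,x_m)=\sum_{\sigma\in\bbS_m}\sgn(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(m)}
\end{equation}
vanishes on $M_n(K)$ for $m=2n$, and that $M_n(K)$ has no polynomial identity of smaller degree. A noncommutative polynomial without constant term is called \emph{central} for $M_n(K)$ if all its values on $M_n(K)$ are scalar matrices and some value is not zero. The oldest example is $[x,y]^2$ for $n=2$. Kaplansky asked whether central polynomials exist for all $n$ (see \cite{Kap}). They do, and they have become a basic tool in the structure theory of rings with polynomial identities. We denote by $\mu_K(n)$ the least degree of a central polynomial for $M_n(K)$.

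Let us review what is known about this number in characteristic zero.

The first constructions are due to Formanek \cite{For72}, in degree $n^2$, and to Razmyslov \cite{Raz}, in degree $3n^2-1$. Halpin \cite{Hal} later reached the degree $n^2$ by Razmyslov's method as well.

For small matrices one has $\mu_K(1)=1$ and $\mu_K(2)=4$, and Drensky and Kasparian \cite{DK83,DK85} proved that $\mu_K(3)=8$. Formanek \cite{For91} conjectured that in general
\begin{equation}\label{eq:formanek}
  \mu_K(n)=\frac{n^2+3n-2}{2}.
\end{equation}

For $n=4$, a central polynomial of the predicted degree $13$ was found by Drensky and Piacentini Cattaneo \cite{DPC}. Drensky \cite{Dre} extended their construction and obtained
\begin{equation}\label{eq:drensky}
  \mu_K(n)\leq (n-1)^2+4\qquad\text{for all } n\geq 3.
\end{equation}
As far as we know, this is the best published bound. Recently Drensky and Kostadinov \cite{DKo} showed that $M_4(K)$ has no central polynomial in two variables of degree at most $12$.

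In this paper we show that the growth of $\mu_K(n)$ is linear. Write $S(x_1,\ldots,x_p\mid z_1,\ldots,z_k)$ for the sum of all products of the $p+k$ arguments, where each product carries the sign of the order in which the $x_i$ appear. We consider
\begin{equation}\label{eq:C-intro}
  C_n=\sum_{\sigma\in\bbS_n}\sum_{j=1}^n \sgn(\sigma)\;
  b_j\, S\big(x_1,\ldots,x_{2n-1}\mid (a_{\sigma(l)}b_l)_{l\neq j}\big)\,a_{\sigma(j)},
\end{equation}
and we let $c_n$ be the result of substituting $1$ for $x_{2n-1}$, $a_1$ and $b_1$. We prove the following.

\begin{theorem*}[See Theorems \ref{thm:central} and \ref{thm:degree}]
Let $n\geq 2$ and let $K$ be a field of characteristic different from $2$. Then $c_n$ is a multilinear central polynomial for $M_n(K)$ of degree $4n-4$. Consequently
\[
  2n-1\leq \mu_K(n)\leq 4n-4 .
\]
\end{theorem*}

The lower bound is an immediate consequence of \cite{AL}; the new part is the upper bound. Since
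\begin{equation}\label{eq:gap}
  \frac{n^2+3n-2}{2}-(4n-4)=\frac{(n-2)(n-3)}{2},
\end{equation}
in characteristic zero the degree of $c_n$ is optimal for $n=2$ and $n=3$, and the conjecture \eqref{eq:formanek} fails in every case that was open. In particular, $M_4(K)$ has a central polynomial of degree $12$. We also obtain central polynomials in two variables of degree $O(n\log n)$, see Corollary~\ref{cor:two}. We do not determine the exact value of $\mu_K(n)$ for $n\geq4$, and we prove no bound in characteristic $2$.

The proof rests on a formula which may be of independent interest. We adjoin to the matrices a generic column vector $v$ and a generic row vector $w$, and we denote by $\bbE$ the Gaussian functional that contracts the $v$'s with the $w$'s in all possible ways. For a matrix $x$, the pair $(xv,wx)$ lies in a fixed hyperplane of a $2n$-dimensional space. Hence $2n-1$ matrices have a determinant $\Omega(x_1,\ldots,x_{2n-1})$ in this hyperplane, which is a polynomial in $v$ and $w$.

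\begin{theorem*}[See Theorem \ref{thm:moments}]
For all $k\geq 0$ and all $n\times n$ matrices $x_i,z_j$ over a commutative ring,
\[
  \bbE\Big(\Omega(x_1,\ldots,x_{2n-1})\prod_{j=1}^k wz_jv\Big)
  =\tr\big(x_1\,S(x_2,\ldots,x_{2n-1}\mid z_1,\ldots,z_k)\big).
\]
\end{theorem*}

Without the factor $\Omega$, the left hand side would be a sum of products of traces. With it, the result is the trace of a single noncommutative polynomial, however large $k$ is. Thus, at the fixed cost of $2n-1$ variables, we may use the rank one matrix $vw$ as often as we wish.

Two classical ideas enter the argument. One is Razmyslov's \cite{Raz}: a determinant absorbs a factor $\tr(y)$, and this produces central polynomials. He uses the determinant of $n^2$ matrices, whereas the formula above allows us to use determinants of $n$ vectors. The other is the use of a matrix with odd Grassmann entries, as in Rosset's proof \cite{Ros} of the Amitsur--Levitzki theorem. We also recall that the link between that theorem and the invariant $\tr s_{2n-1}$, which is our case $k=0$ up to a scalar, goes back to Kostant \cite{Kos}.

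\subsubsection*{Structure of the paper}
Section~\ref{sec:shuffled} introduces the polynomials $S$, $C_n$ and $c_n$. The moment formula is the subject of Section~\ref{sec:moments}. From it we deduce in Section~\ref{sec:central} that $C_n$ takes scalar values. Section~\ref{sec:degree} exhibits a nonzero value of $c_n$ and draws the consequences for $\mu_K(n)$. Three computations with the determinant $\Omega$ are postponed to Section~\ref{sec:proofs}.

\section{Shuffled standard polynomials}
\label{sec:shuffled}

Throughout the paper $n\geq2$ is a fixed integer and all rings have a unit. We write $\bbS_m$ for the symmetric group, $E_{ij}$ for the matrix units and $1$ for the identity matrix.

\begin{definition}\label{def:S}
Let $W$ be a word in which each of the letters $x_1,\ldots,x_p$ and $z_1,\ldots,z_k$ occurs exactly once. If deleting the $z_j$ leaves the word $x_{\sigma(1)}\cdots x_{\sigma(p)}$, we set $\sgn(W)=\sgn(\sigma)$. The \emph{shuffled standard polynomial} is
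\begin{equation}\label{eq:S}
  S(x_1,\ldots,x_p\mid z_1,\ldots,z_k)=\sum_W \sgn(W)\,W,
\end{equation}
where the sum runs over all $(p+k)!$ such words.
\end{definition}

This polynomial is alternating in the $x_i$ and symmetric in the $z_j$. For $k=0$ it is the standard polynomial $s_p$.

From now on $\mathbf x$ stands for a sequence $(x_1,\ldots,x_{2n-1})$. For matrices $x_i,z_j$ over a commutative ring we put
\begin{equation}\label{eq:T}
  T(\mathbf x\mid z_1,\ldots,z_k)=\tr\big(x_1\,S(x_2,\ldots,x_{2n-1}\mid z_1,\ldots,z_k)\big),
\end{equation}
and we write $T(\mathbf x)$ if $k=0$.

\begin{lemma}\label{lem:cyclic}
We have $\tr s_{2n-1}(\mathbf x)=(2n-1)\,T(\mathbf x)$. Moreover, for all $k\geq 0$,
\begin{equation}\label{eq:open}
  T(\mathbf x\mid z,z_1,\ldots,z_k)=\tr\big(z\,S(\mathbf x\mid z_1,\ldots,z_k)\big)
\end{equation}
and
\begin{equation}\label{eq:insert}
\begin{split}
  T(\mathbf x\mid z,z_1,\ldots,z_k)
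  ={}&\sum_{i=1}^{2n-1}T(x_1,\ldots,zx_i,\ldots,x_{2n-1}\mid z_1,\ldots,z_k)\\
  &+\sum_{j=1}^k T(\mathbf x\mid z_1,\ldots,zz_j,\ldots,z_k).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Move the first letter of a word $W$ to its end. The order of the $x_i$ either stays the same or changes by a cycle of length $2n-1$, which is an even permutation. Hence $\sgn(W)\tr(W)$ depends only on the cyclic word defined by $W$. A cyclic word has exactly one representative beginning with a prescribed letter. Choosing the letter $x_1$, we see that $T$ is the sum of $\sgn(W)\tr(W)$ over all cyclic words. This gives the first claim, and choosing the letter $z$ gives \eqref{eq:open}.

For \eqref{eq:insert}, sort the cyclic words according to the letter $u$ that follows $z$. If we regard $zu$ as a single letter, those with a given $u$ correspond bijectively to the cyclic words in the $x_i$ and $z_1,\ldots,z_k$. This bijection preserves signs.
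\end{proof}

\begin{definition}\label{def:C}
In the free ring on the variables $x_1,\ldots,x_{2n-1}$, $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$ we define
\begin{equation}\label{eq:C}
  C_n=\sum_{\sigma\in\bbS_n}\sum_{j=1}^n \sgn(\sigma)\;
  b_j\, S\big(\mathbf x\mid (a_{\sigma(l)}b_l)_{l\neq j}\big)\,a_{\sigma(j)}.
\end{equation}
Here the second group of arguments of $S$ consists of the $n-1$ products $a_{\sigma(l)}b_l$ with $l\neq j$. We define $c_n$ by substituting
\begin{equation}\label{eq:ones}
  x_{2n-1}=a_1=b_1=1
\end{equation}
in $C_n$.
\end{definition}

Each monomial of $C_n$ contains each of the $4n-1$ variables exactly once. So $c_n$ is multilinear in the remaining $4n-4$ variables, and it has integer coefficients.

\begin{example}\label{ex:two}
Let $n=2$ and write $a=a_2$, $b=b_2$. Inserting the letter $x_3=1$ in the four possible places of each word in $x_1,x_2,z$, one finds that $f(z)=S(x_1,x_2,1\mid z)$ equals $2\big([x_1,x_2]\,z+z\,[x_1,x_2]\big)$. Therefore
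\begin{align*}
  c_2&=f(ab)+b\,f(1)\,a-f(b)\,a-b\,f(a)\\
  &=2\big([x_1,x_2][a,b]+[a,b][x_1,x_2]\big).
\end{align*}
Up to the factor $2$, this is the familiar central polynomial for $2\times2$ matrices.
\end{example}

\begin{remark}\label{rem:alternating}
The polynomial $C_n$ is alternating in each of its three families of variables. Hence a fourth substitution of $1$ for a variable gives zero, and the degree cannot be lowered any further in this way.
\end{remark}

\section{A Gaussian moment formula}
\label{sec:moments}

Let $R$ be a ring and consider the polynomial ring
\[
  R[v,w]=R[v_1,\ldots,v_n,w_1,\ldots,w_n]
\]
in $2n$ central variables. We regard $v$ as a column and $w$ as a row. For $z\in M_n(R)$ and $P\in R[v,w]$ we set
\begin{equation}\label{eq:bracket}
  \br z=wzv=\sum_{i,j}w_iz_{ij}v_j,\qquad
  \partial_zP=\sum_{i,j}w_iz_{ij}\frac{\partial P}{\partial w_j}.
\end{equation}
Then $\partial_z\br{z'}=\br{zz'}$. If $R$ is commutative, $\partial_z$ is a derivation. A noncommutative $R$ will be needed only in the proof of Lemma~\ref{lem:mean}.

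\begin{definition}\label{def:E}
The \emph{Gaussian functional} $\bbE\colon R[v,w]\to R$ is the $R$-linear map given in multi-index notation by
\begin{equation}\label{eq:E}
  \bbE(w^\alpha v^\beta)=
  \begin{cases}
    \alpha_1!\cdots\alpha_n! &\text{if }\alpha=\beta,\\
    0&\text{otherwise.}
  \end{cases}
\end{equation}
\end{definition}

For $R=\C$ this is the expectation when $v$ is a standard complex Gaussian vector and $w$ is its conjugate transpose. The next lemma is the usual Gaussian integration by parts.

\begin{lemma}\label{lem:parts}
For all $z\in M_n(R)$ and $P\in R[v,w]$ we have
\begin{equation}\label{eq:parts}
  \bbE\big(\br z\,P\big)=\bbE\big(\tr(z)\,P+\partial_zP\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\bbE(v_jQ)=\bbE(\partial Q/\partial w_j)$ for all $Q$. Indeed, for $Q=w^\alpha v^\beta$ both sides vanish unless $\alpha$ is obtained from $\beta$ by adding $1$ to the $j$-th entry, and in that case both equal $\alpha_1!\cdots\alpha_n!$. Apply this to $Q=w_iP$, multiply by $z_{ij}$ on the left and sum over $i$ and $j$.
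\end{proof}

For the rest of this section $R$ is commutative. Given $x_1,\ldots,x_{2n-1}\in M_n(R)$ and a column $p$ of length $n$, consider the $2n\times2n$ determinant
\begin{equation}\label{eq:D}
  D(\mathbf x;p)=\det
  \begin{pmatrix}
    (x_1v)^t & wx_1\\
    \vdots&\vdots\\
    (x_{2n-1}v)^t & wx_{2n-1}\\
    p^t&0
  \end{pmatrix}.
\end{equation}
We fix the sign $\kappa=(-1)^{n(n+1)/2}$.

\begin{lemma}\label{lem:Omega}
There is a unique polynomial $\Omega(\mathbf x)$ with integer coefficients in the entries of $v$, $w$ and the $x_i$ such that
\begin{equation}\label{eq:Omega}
  D(\mathbf x;p)=\kappa\,(wp)\,\Omega(\mathbf x)
\end{equation}
for all $p$. It is homogeneous of degree $n-1$ in $w$ and linear in each $x_i$.
\end{lemma}

\begin{proof}
Let the entries of the $x_i$, of $v$ and of $w$ be independent variables over $\Z$, and let $L$ be the field of fractions of the resulting polynomial ring. The first $2n-1$ rows $r_1,\ldots,r_{2n-1}$ of \eqref{eq:D} lie in the kernel of the nonzero linear form
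\[
  \ell\colon L^{2n}\to L,\qquad \ell(\xi^t,\eta)=w\xi-\eta v .
\]
This kernel has dimension $2n-1$, so the linear form $r\mapsto\det(r_1,\ldots,r_{2n-1},r)$ vanishes on it. Hence this form equals $\kappa\,\Omega\,\ell$ for a unique $\Omega\in L$, which gives \eqref{eq:Omega}. Evaluating on standard basis vectors, we see that $w_1\Omega$ and $v_1\Omega$ are polynomials with integer coefficients. By unique factorization, so is $\Omega$. The last assertion follows from \eqref{eq:Omega}, because $D(\mathbf x;p)$ is homogeneous of degree $n$ in $w$ and linear in each $x_i$.
\end{proof}

We can now state the moment formula. Its proof uses two properties of $\Omega$ that are verified in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:moments}
Let $R$ be a commutative ring. For all $k\geq0$ and all $x_i,z_j\in M_n(R)$ we have
\begin{equation}\label{eq:moments}
  \bbE\big(\Omega(\mathbf x)\,\br{z_1}\cdots\br{z_k}\big)=T(\mathbf x\mid z_1,\ldots,z_k).
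\end{equation}
\end{theorem}

\begin{proof}
We use induction on $k$. The case $k=0$ is Lemma~\ref{lem:mean}. Suppose that \eqref{eq:moments} holds for some $k$ and all choices of the matrices, and put $Z=\br{z_1}\cdots\br{z_k}$. By Lemma~\ref{lem:parts} and the Leibniz rule,
\[
  \bbE\big(\Omega(\mathbf x)\br z\,Z\big)
  =\bbE\Big(\big(\tr(z)\,\Omega(\mathbf x)+\partial_z\Omega(\mathbf x)\big)Z\Big)
  +\bbE\big(\Omega(\mathbf x)\,\partial_zZ\big).
\]
By Lemma~\ref{lem:covariance} and the identity $\partial_z\br{z_j}=\br{zz_j}$, the right hand side is
\[
  \sum_{i=1}^{2n-1}\bbE\big(\Omega(x_1,\ldots,zx_i,\ldots,x_{2n-1})\,Z\big)
  +\sum_{j=1}^k\bbE\big(\Omega(\mathbf x)\br{z_1}\cdots\br{zz_j}\cdots\br{z_k}\big).
\]
The induction hypothesis applies to every summand. By \eqref{eq:insert} the total is $T(\mathbf x\mid z,z_1,\ldots,z_k)$.
\end{proof}

\section{Centrality}
\label{sec:central}

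Let $R$ be a commutative ring and let $\mathbf a=(a_1,\ldots,a_n)$ and $\mathbf b=(b_1,\ldots,b_n)$ be sequences in $M_n(R)$. Denote by $A$ the matrix with rows $wa_1,\ldots,wa_n$ and by $B$ the matrix with columns $b_1v,\ldots,b_nv$. We set
\begin{equation}\label{eq:H}
  H(\mathbf a,\mathbf b)=\det\big(\br{a_ib_j}\big)_{i,j=1}^n=\det(A)\det(B).
\end{equation}

\begin{lemma}\label{lem:absorb}
For every $y\in M_n(R)$ we have
\begin{equation}\label{eq:absorb}
  \tr(y)\,H(\mathbf a,\mathbf b)
  =\sum_{\sigma\in\bbS_n}\sum_{j=1}^n\sgn(\sigma)\,
  \br{a_{\sigma(j)}\,y\,b_j}\prod_{l\neq j}\br{a_{\sigma(l)}b_l}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon$ be a variable. The matrix $A(1+\varepsilon y)B$ has entries $\br{a_ib_j}+\varepsilon\br{a_iyb_j}$, and its determinant is $\det(1+\varepsilon y)\,H(\mathbf a,\mathbf b)$. Compare the coefficients of $\varepsilon$.
\end{proof}

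\begin{theorem}\label{thm:central}
Let $R$ be a commutative ring. For all $x_i,a_i,b_i\in M_n(R)$ we have
\begin{equation}\label{eq:central}
  C_n(\mathbf x,\mathbf a,\mathbf b)=\bbE\big(\Omega(\mathbf x)\,H(\mathbf a,\mathbf b)\big)\cdot 1 .
\end{equation}
In particular, all values of $C_n$ and of $c_n$ on $M_n(R)$ are scalar matrices.
\end{theorem}

\begin{proof}
Let $u=\bbE(\Omega(\mathbf x)H(\mathbf a,\mathbf b))\in R$ and let $y\in M_n(R)$. We multiply \eqref{eq:absorb} by $\Omega(\mathbf x)$ and apply $\bbE$. Using Theorem~\ref{thm:moments} and then \eqref{eq:open}, we get
\begin{align*}
  \tr(y)\,u
  &=\sum_{\sigma,j}\sgn(\sigma)\,
    T\big(\mathbf x\mid a_{\sigma(j)}yb_j,\,(a_{\sigma(l)}b_l)_{l\neq j}\big)\\
  &=\sum_{\sigma,j}\sgn(\sigma)
    \tr\Big(a_{\sigma(j)}\,y\,b_j\,S\big(\mathbf x\mid (a_{\sigma(l)}b_l)_{l\neq j}\big)\Big)\\
  &=\tr\big(y\,C_n(\mathbf x,\mathbf a,\mathbf b)\big).
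\end{align*}
Letting $y$ run over the matrix units yields \eqref{eq:central}. Every value of $c_n$ is a value of $C_n$, so the last claim follows.
\end{proof}

\section{The least degree of a central polynomial}
\label{sec:degree}

It remains to see that $c_n$ is not an identity. We use the following substitution, which extends \eqref{eq:ones}:
\begin{gather}
  x_{2i-1}=E_{i,i+1},\quad x_{2i}=E_{i+1,i}\quad(1\leq i\leq n-1),\qquad x_{2n-1}=1,\label{eq:subx}\\
  a_1=b_1=1,\qquad a_i=b_i=E_{ii}\quad(1<i<n),\qquad a_n=E_{1n},\quad b_n=E_{n1}.\label{eq:subab}
\end{gather}
We abbreviate $t_i=w_iv_i$.

\begin{prop}\label{prop:value}
The value of $c_n$ at the matrices \eqref{eq:subx} and \eqref{eq:subab} of $M_n(\Z)$ is $\pm2^n\cdot1$ if $n$ is even and $\pm2^{n-1}\cdot1$ if $n$ is odd.
\end{prop}

\begin{proof}
For the substitution \eqref{eq:subab}, the matrix $A$ is upper triangular with diagonal entries $w_1,w_2,\ldots,w_{n-1},w_1$. Likewise $B$ is lower triangular with diagonal entries $v_1,v_2,\ldots,v_{n-1},v_1$. Hence $H(\mathbf a,\mathbf b)=t_1^2\,t_2\cdots t_{n-1}$. Together with Lemma~\ref{lem:path} this gives
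\[
  \Omega(\mathbf x)\,H(\mathbf a,\mathbf b)=\pm\, t_1^2\cdots t_{n-1}^2\sum_{k=1}^n(-1)^{k-1}t_k .
\]
By \eqref{eq:E}, the monomial $t_1^2\cdots t_{n-1}^2\,t_k$ is sent by $\bbE$ to $3\cdot2^{n-1}$ if $k<n$ and to $2^{n-1}$ if $k=n$. Therefore
\[
  \bbE\big(\Omega(\mathbf x)H(\mathbf a,\mathbf b)\big)
  =\pm\,2^{n-1}\Big(3\sum_{k=1}^{n-1}(-1)^{k-1}+(-1)^{n-1}\Big).
\]
The last bracket equals $2$ for even $n$ and $1$ for odd $n$. We conclude by Theorem~\ref{thm:central}.
\end{proof}

For $n=2$ the value is $4$, as one also sees from Example~\ref{ex:two}.

\begin{theorem}\label{thm:degree}
Let $n\geq2$ and let $K$ be a field of characteristic different from $2$. Then $c_n$ is a multilinear central polynomial for $M_n(K)$ of degree $4n-4$, and
\begin{equation}\label{eq:bounds}
  2n-1\leq\mu_K(n)\leq4n-4 .
\end{equation}
\end{theorem}

\begin{proof}
The polynomial $c_n$ is multilinear in $4n-4>0$ variables, so it has no constant term. Its values are scalar by Theorem~\ref{thm:central}, and one of them is nonzero by Proposition~\ref{prop:value}. This proves the first claim and the upper bound.

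If $c$ is any central polynomial for $M_n(K)$ and $y$ is a new variable, then $cy-yc$ is a nonzero polynomial identity of $M_n(K)$ of degree $\deg c+1$. Such an identity has degree at least $2n$ by \cite{AL}, and the lower bound follows.
\end{proof}

\begin{corollary}\label{cor:formanek}
Let $K$ have characteristic zero. Then Formanek's formula \eqref{eq:formanek} holds if and only if $n\leq3$.
\end{corollary}

\begin{proof}
For $n\leq 3$ the values $1$, $4$ and $8$ are known, see \cite{DK83,DK85,For91}. For $n\geq4$ combine \eqref{eq:bounds} with \eqref{eq:gap}.
\end{proof}

The polynomial $c_4$ has degree $12$ and is alternating in six of its variables. It therefore vanishes when its variables are replaced by linear combinations of two letters, in agreement with \cite{DKo}. Substituting longer words does give central polynomials in two variables.

\begin{corollary}\label{cor:two}
Let $K$ be an infinite field of characteristic different from $2$. Then $M_n(K)$ has a homogeneous central polynomial in two variables of degree $8(n-1)\lceil\log_2n\rceil$.
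\end{corollary}

\begin{proof}
Let $d=\lceil\log_2n\rceil$. Klep and \v Spenko \cite{KS} proved that the words of length $2d$ in a generic $g$-tuple of $n\times n$ matrices span the full matrix algebra whenever $g^{2d}\geq n^2$. So there are $X,Y\in M_n(K)$ whose words of length $2d$ span $M_n(K)$. Since $c_n$ is multilinear and not an identity, there are words $W_1,\ldots,W_{4n-4}$ of length $2d$ in two letters such that $c_n(W_1,\ldots,W_{4n-4})$ does not vanish at $(X,Y)$. This polynomial takes only scalar values, and it is homogeneous of degree $2d(4n-4)$.
\end{proof}

\begin{remark}
In characteristic zero the upper bound in \eqref{eq:bounds} is attained for $n=2$ and $n=3$. We do not know whether $\mu_K(n)=4n-4$ for all $n\geq 2$.
\end{remark}

\section{Proofs}
\label{sec:proofs}

We finally establish the three facts about $\Omega$ that were used above. The arguments rely only on Lemmas~\ref{lem:cyclic}, \ref{lem:parts} and~\ref{lem:Omega}.

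\begin{lemma}\label{lem:covariance}
For all matrices $z,x_1,\ldots,x_{2n-1}$ over a commutative ring we have
\begin{equation}\label{eq:covariance}
  \tr(z)\,\Omega(\mathbf x)+\partial_z\Omega(\mathbf x)
  =\sum_{i=1}^{2n-1}\Omega(x_1,\ldots,zx_i,\ldots,x_{2n-1}).
\end{equation}
\end{lemma}

\begin{proof}
In this proof we indicate the dependence on $w$ by a subscript. Let $g$ be an $n\times n$ matrix and write $g\mathbf x=(gx_1,\ldots,gx_{2n-1})$. The matrix defining $D_w(g\mathbf x;gp)$ has the rows
\[
  \big((x_iv)^tg^t,\ (wg)x_i\big)\qquad\text{and}\qquad(p^tg^t,\ 0).
\]
It is obtained from the matrix defining $D_{wg}(\mathbf x;p)$ by right multiplication with the block diagonal matrix with blocks $g^t$ and $1$. Thus $D_w(g\mathbf x;gp)=\det(g)\,D_{wg}(\mathbf x;p)$, and \eqref{eq:Omega} gives
\[
  (wgp)\,\Omega_w(g\mathbf x)=\det(g)\,(wgp)\,\Omega_{wg}(\mathbf x).
\]
When all entries are independent variables over $\Z$, we may cancel $wgp$. Hence
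\begin{equation}\label{eq:group}
  \Omega_w(g\mathbf x)=\det(g)\,\Omega_{wg}(\mathbf x)
\end{equation}
holds over every commutative ring. Now take $g=1+\varepsilon z$ with $\varepsilon^2=0$. Then $\det(g)=1+\varepsilon\tr(z)$ and $\Omega_{wg}=\Omega_w+\varepsilon\,\partial_z\Omega_w$. Since $\Omega$ is linear in each $x_i$, the coefficient of $\varepsilon$ in \eqref{eq:group} is \eqref{eq:covariance}.
\end{proof}

\begin{lemma}\label{lem:mean}
For all matrices $x_1,\ldots,x_{2n-1}$ over a commutative ring we have $\bbE(\Omega(\mathbf x))=T(\mathbf x)$.
\end{lemma}

\begin{proof}
Both sides are polynomials with integer coefficients in the entries of the $x_i$. We may therefore assume that these entries lie in a commutative $\Q$-algebra. Let $R$ be the exterior algebra over it with generators $\theta_1,\ldots,\theta_{2n-1},\theta$, and put
\[
  \psi=\sum_{i=1}^{2n-1}\theta_ix_i\in M_n(R),\qquad
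  \Theta=\theta_1\cdots\theta_{2n-1},\qquad
  X_k=\frac{\br{\psi^2}^k}{k!}\quad(k\geq0).
\]
The entries of $\psi$ are odd, and the elements $X_k$ are central in $R[v,w]$.

We first express $\Omega$ through $\psi$. Consider the column $\xi=\psi v+\theta v$ and the row $\eta=w\psi$. Their entries $\xi_1,\ldots,\xi_n,\eta_1,\ldots,\eta_n$ are linear combinations of $\theta_1,\ldots,\theta_{2n-1},\theta$, and the coefficients are the columns of the matrix \eqref{eq:D} with $p=v$. Hence
\[
  \xi_1\cdots\xi_n\,\eta_1\cdots\eta_n=D(\mathbf x;v)\,\Theta\,\theta
  =\kappa\,\br1\,\Omega(\mathbf x)\,\Theta\,\theta .
\]
The elements $\eta_i\xi_i$ commute and have square zero, so
\[
  \frac{(\eta\xi)^n}{n!}=\prod_{i=1}^n\eta_i\xi_i
  =\kappa\,\xi_1\cdots\xi_n\,\eta_1\cdots\eta_n
  =\br1\,\Omega(\mathbf x)\,\Theta\,\theta .
\]
On the other hand $\eta\xi=\br{\psi^2}+\br\psi\theta$, so the left hand side equals $X_n+\br\psi X_{n-1}\theta$. Comparing the terms that contain $\theta$, we obtain
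\begin{equation}\label{eq:pfaffian}
  \br1\,\Omega(\mathbf x)\,\Theta=\br\psi\,X_{n-1}.
\end{equation}

Next we apply $\bbE$ to the right hand side of \eqref{eq:pfaffian}. For $j,k\geq1$ we have $\partial_{\psi^j}X_k=\br{\psi^{j+2}}X_{k-1}$, and Lemma~\ref{lem:parts} gives
\begin{equation}\label{eq:recursion}
  \bbE\big(\br{\psi^j}X_k\big)=\tr(\psi^j)\,\bbE(X_k)+\bbE\big(\br{\psi^{j+2}}X_{k-1}\big).
\end{equation}
Moreover $\bbE(\br{\psi^j}X_0)=\tr(\psi^j)$. If $j$ is even, then $\psi$ and $\psi^{j-1}$ both have odd entries, so $\tr(\psi\,\psi^{j-1})=-\tr(\psi^{j-1}\psi)$ and $\tr(\psi^j)=0$. Repeated use of \eqref{eq:recursion} with even $j$ therefore shows that
\[
  k\,\bbE(X_k)=\bbE\big(\br{\psi^2}X_{k-1}\big)=\tr(\psi^{2k})=0\qquad\text{for all }k\geq1 .
\]
So the first summand on the right of \eqref{eq:recursion} vanishes for odd $j$ as well. Starting from $j=1$ and $k=n-1$, and using Lemma~\ref{lem:cyclic}, we get
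\begin{equation}\label{eq:right}
  \bbE\big(\br\psi X_{n-1}\big)=\tr(\psi^{2n-1})=\tr s_{2n-1}(\mathbf x)\,\Theta=(2n-1)\,T(\mathbf x)\,\Theta .
\end{equation}

For the left hand side of \eqref{eq:pfaffian} we use Lemma~\ref{lem:parts} with $z=1$. The operator $\partial_z$ is then the Euler operator in $w$, and $\Omega(\mathbf x)$ has degree $n-1$ in $w$. Thus
\begin{equation}\label{eq:left}
  \bbE\big(\br1\,\Omega(\mathbf x)\big)=\big(n+(n-1)\big)\,\bbE\big(\Omega(\mathbf x)\big).
\end{equation}
The lemma follows from \eqref{eq:pfaffian}, \eqref{eq:right} and \eqref{eq:left} after division by $2n-1$.
\end{proof}

\begin{lemma}\label{lem:path}
For the matrices \eqref{eq:subx} we have
\begin{equation}\label{eq:path}
  \Omega(\mathbf x)=\pm\,t_2\cdots t_{n-1}\sum_{k=1}^n(-1)^{k-1}t_k ,
\end{equation}
where the product $t_2\cdots t_{n-1}$ is $1$ for $n=2$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_n,f_1,\ldots,f_n$ be the standard basis of the space of rows of length $2n$. Take for $p$ the first standard column, so that $D(\mathbf x;p)=\kappa\,w_1\Omega(\mathbf x)$. In the matrix \eqref{eq:D}, multiply the column of $e_i$ by $w_i$ and the column of $f_i$ by $v_i$, for all $i$. This multiplies the determinant by $t_1\cdots t_n$. The row that belongs to a matrix unit $E_{ij}$ is $v_je_i+w_if_j$, and it becomes $w_iv_j(e_i+f_j)$. The row that belongs to the identity matrix becomes
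\[
  r=\sum_{k=1}^nt_k(e_k+f_k),
\]
and the last row becomes $w_1e_1$. Extracting the scalar factors from the rows and cancelling $w_1$, we find
\begin{equation}\label{eq:scaled}
  t_1\cdots t_n\,\Omega(\mathbf x)=\pm\,\Delta\prod_{i=1}^{n-1}t_it_{i+1},
\end{equation}
where $\Delta$ is the determinant of $r$ together with the $2n-1$ vectors
\begin{equation}\label{eq:vectors}
  e_1,\qquad e_i+f_{i+1},\qquad e_{i+1}+f_i\qquad(1\leq i\leq n-1).
\end{equation}

The vectors \eqref{eq:vectors} and $f_1$ generate $\Z^{2n}$, since from $e_i$ and $f_i$ they produce $f_{i+1}$ and $e_{i+1}$. Hence they form a basis of $\Z^{2n}$. It follows that $\Delta=\pm\lambda(r)$, where $\lambda$ is the linear form that vanishes on \eqref{eq:vectors} and takes the value $1$ on $f_1$. By induction on $k$,
\[
  \big(\lambda(e_k),\lambda(f_k)\big)=
  \begin{cases}
    (0,1)&\text{if $k$ is odd},\\
    (-1,0)&\text{if $k$ is even}.
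  \end{cases}
\]
So $\lambda(r)=\sum_k(-1)^{k-1}t_k$, and \eqref{eq:path} follows from \eqref{eq:scaled}.
\end{proof}

\end{document}
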